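\documentclass[11pt]{article}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,tikz}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hp}{\tfrac{\pi}{2}}
\newcommand{\qp}{\tfrac{\pi}{4}}
\newcommand{\nit}{\noindent}
\newcommand{\qed}{\hfill$\square$\medskip}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Chaotic orbits of the ABC flow when $A,B,C$\\ form an obtuse triangle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\nit We show that the Arnold--Beltrami--Childress (ABC) system
\begin{align*}
\dot x&=A\sin z+C\cos y\\
\dot y&=B\sin x+A\cos z\\
\dot z&=C\sin y+B\cos x
\end{align*}
has positive topological entropy on the three-torus whenever $A,B,C$ are the side lengths of an obtuse triangle. The same holds for the 5-2-2 flow of dynamo theory. For these parameters, every directed walk in the Manhattan lattice is followed by an orbit. The proof is a shooting argument that needs neither a small parameter nor a computer. As an application, these flows have horseshoes, exponentially many closed orbits, and no nonconstant real-analytic first integral.
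\end{abstract}

\section{Introduction}

The ABC vector fields
\begin{equation}\label{abc}
u_{A,B,C}=(A\sin z+C\cos y,\ B\sin x+A\cos z,\ C\sin y+B\cos x)
\end{equation}
are equal to their own curl, and therefore solve the steady Euler equations on $(\R/2\pi\Z)^3$. Arnold \cite{Ar} proposed them as ideal flows whose streamlines need not lie on surfaces, and the computations of H\'enon \cite{He} supported this. They are integrable if $ABC=0$. Since the study of Dombre et al.\ \cite{D}, they have been expected to be chaotic in all other cases. After translating and cyclically permuting the coordinates, we may assume that $A,B,C>0$ and that $A$ is the largest of the three. The field then has no zeros exactly when $A^2>B^2+C^2$.

The published proofs of chaos that we know of are perturbative. They apply Melnikov's method near an integrable flow, and require one of the coefficients to be sufficiently small \cite{Ga,ZKLH}. Away from that regime, the absence of analytic or meromorphic first integrals has been established for various flows with two equal coefficients \cite{Z1,Z2,MP}; see also \cite{SL} for recent work on $C^1$ non-integrability. Non-integrability alone does not give positive entropy. Chaos is also known for random Beltrami fields \cite{EPR}, but that says nothing about a prescribed field. We are not aware of a proof of positive entropy for any explicitly given triple $(A,B,C)$.

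Here we prove it on an explicit region of parameters. Our starting point is the work of Xin, Yu and Zlato\v s \cite{XYZ}, who were interested in flame speeds rather than chaos. For $A=B=C=1$, they followed a segment of initial data through a prism, showed that its ends leave through different faces, and concluded that some orbit hits the edge between those faces. Symmetries of the flow then extend this orbit to one that is periodic modulo a translation. We first use their method to find an orbit that makes a quarter turn. We then use that orbit as a wall of a second region, in which the shooting can be repeated indefinitely with a free choice between two exits each time.

It is convenient to replace $(x,y,z)$ in \eqref{abc} by $(\hp-x,-y,-\hp-z)$. The system becomes
\begin{equation}\label{sys}
\begin{aligned}
\dot x&=P:=A\cos z-C\cos y\\
\dot y&=Q:=A\sin z-B\cos x\\
\dot z&=H:=C\sin y-B\sin x.
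\end{aligned}
\end{equation}
Tile the $xy$-plane by the squares $K_{m,n}=(m\pi,n\pi)+[-\hp,\hp]^2$ with $(m,n)\in\Z^2$. A \emph{Manhattan walk} is a sequence $(m_k,n_k)_{k\ge0}$ that starts at $(0,0)$ and in which every step is of one of the two forms
\[
(m,n)\to(m+(-1)^n,\,n),\qquad (m,n)\to(m,\,n+(-1)^m).
\]
It thus follows a grid of one-way streets with alternating directions.

\begin{theo}\label{main}
Let $A,B,C>0$ satisfy $A^2>B^2+C^2$, and assume that either
\[
{\rm (a)}\quad A\le B+C,\qquad\text{or}\qquad {\rm (b)}\quad B=C\ \text{ and }\ A\le\tfrac52B.
\]
Then there is $T>1$ with the following property. For each Manhattan walk $(m_k,n_k)$ there are $z_0\in[0,\hp]$ and times $0=t_0<t_1<\cdots$, with $T^{-1}\le t_{k+1}-t_k\le T$, such that the solution of \eqref{sys} starting at $(-\hp,-\hp,z_0)$ satisfies
\[
(x(t),y(t))\in K_{m_k,n_k}\qquad\text{for all $k\ge0$ and $t\in[t_k,t_{k+1}]$.}
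\]
The topological entropy of the ABC flow on $(\R/2\pi\Z)^3$ is at least $\frac{\log 2}{2T}>0$.
\end{theo}

{\it Remarks.} 1. Case (a) contains all obtuse triangles, for instance $(A,B,C)=(4,3,2)$. Case (b) contains $(A,B,C)=(5,2,2)$. Conditions (a) and (b) are used only in Lemma \ref{turn}. The theorem holds whenever $A^2>B^2+C^2$ and the orbit described in that lemma exists.\smallskip

2. We do not settle the question for all $ABC\neq0$. Flows with stagnation points, including the 1-1-1 flow and H\'enon's example $(\sqrt3,\sqrt2,1)$, are not covered. Neither are flows in which $A$ is much larger than $B+C$.\smallskip

3. The mechanism has a precedent in a theorem of Denvir and MacKay \cite{DM}, by which a contractible closed geodesic on a two-torus forces positive entropy. Their theorem does not apply to \eqref{sys}, which is not a Riemannian geodesic flow. The use of repeated shooting to produce symbolic dynamics is also well established; see \cite{HT,KY,PZ}. What has to be found here is a region for which it works. Lemmas \ref{time} and \ref{fold} are the estimates that make this possible.

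\medskip

\nit{\bf Applications to integrability and dynamos.} A $C^\infty$ flow without fixed points on a closed three-manifold, with topological entropy $h>0$, has a hyperbolic horseshoe. This is the version for flows \cite{LiY} of Katok's theorem \cite{Ka}. Such a flow also has at least $ce^{ht}/t$ closed orbits of period at most $t$, for some $c>0$ and all large $t$ \cite{LS}. For a real-analytic flow, a horseshoe excludes nonconstant real-analytic first integrals \cite[Chapter III]{Mo}. We therefore obtain the following.

\begin{cor}
Under the hypotheses of Theorem \ref{main}, the ABC flow on $(\R/2\pi\Z)^3$ has a hyperbolic horseshoe, the number of its closed orbits grows exponentially with the period, and all its real-analytic first integrals are constant.
\end{cor}

Horseshoes persist under $C^1$-small perturbations, so the entropy is also positive for all nearby parameters.

The 5-2-2 flow is a standard candidate for a fast dynamo without stagnation points; see the survey \cite{Gal}. Klapper and Young \cite{KlY} proved that a smooth flow can be a fast dynamo only if its topological entropy is positive. Theorem \ref{main} verifies this necessary condition for the 5-2-2 flow. It does not prove dynamo action.

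\section{Proof of Theorem \ref{main}}

We write $X=(x,y,z)$. Along solutions of \eqref{sys},
\begin{equation}\label{acc}
\dot P=B(A\sin z\sin x-C\sin y\cos x),\qquad
\dot Q=C(A\cos z\sin y-B\sin x\cos y).
\end{equation}
The horizontal velocity is $(P,Q)=A(\cos z,\sin z)-(C\cos y,B\cos x)$. Its length is at least $A-\sqrt{B^2+C^2}>0$, and its scalar product with $(\cos z,\sin z)$ is positive. Let $\theta$ be its polar angle, chosen so that $|\theta-z|<\hp$. Then
\[
\frac{\partial\theta}{\partial z}=\frac{A(P\cos z+Q\sin z)}{P^2+Q^2}>0,
\]
so a point $X$ is determined by $x$, $y$ and $\theta$.

We will use the maps
\begin{align*}
S_1(X)&=(x-\pi,\,-y,\,-z), & S_2(X)&=(-x,\,y-\pi,\,\pi-z),\\
R(X)&=(-x,\,-y,\,z), & J(X)&=(y,\,x,\,\hp-z).
\end{align*}
Both $S_1$ and $S_2$ take solutions to solutions, and they replace $\theta$ by $-\theta$ and $\pi-\theta$, respectively. The map $R$ takes solutions to time-reversed solutions and preserves $P$, $Q$ and $\theta$. The map $J$ takes solutions to solutions of the system with $B$ and $C$ exchanged. It replaces $\theta$ by $\hp-\theta$, and $JS_1J=S_2$.

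In Step 1 we find an orbit that turns around a corner of $K=K_{0,0}$. In Step 2 we use it to define a region $M$ over $K$ (see Figure 1) and describe how orbits leave $M$. Step 3 contains the repeated shooting, and Step 4 the entropy bound.

\begin{figure}[h]
\begin{center}
\begin{tikzpicture}[scale=1.05]
\fill[gray!25] (-2,0.6) to[out=0,in=-90] (-0.6,2) -- (-2,2) -- cycle;
\fill[gray!25] (0.6,-2) to[out=90,in=180] (2,-0.6) -- (2,-2) -- cycle;
\draw[thick] (-2,-2) rectangle (2,2);
\draw[very thick,->] (-2,0.6) to[out=0,in=-90] (-0.6,2);
\draw[very thick,->] (0.6,-2) to[out=90,in=180] (2,-0.6);
\draw[thick,dotted,->] (-2,-2) to[out=35,in=180] (2,0.6);
\draw[thick,dotted,->] (-2,-2) to[out=55,in=-90] (0.6,2);
\fill (-2,-2) circle (0.07);
\draw (-1.25,1.3) node {$\Gamma_+$};
\draw (1.3,-1.3) node {$\Gamma_-$};
\draw (1.3,1.3) node {$\Omega$};
\draw (2.4,0.7) node {$E_1$};
\draw (0.7,2.3) node {$E_2$};
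\draw (-2.2,-2.35) node {$(-\frac\pi2,-\frac\pi2)$};
\end{tikzpicture}
\caption{The projection $\Omega$ of $M$ (unshaded) and the two exits, drawn schematically.}
\end{center}
\end{figure}

\nit{\bf Step 1:} We begin with the quarter turn. In case (a), the argument adapts the shooting and the comparison estimates of \cite{XYZ}.

\begin{lem}\label{turn}
There are a solution $X_*$ of \eqref{sys} and a time $t_*>0$ such that
\[
X_*(0)=(-\hp,y_*,0),\qquad X_*(t_*)=(x_*,\hp,\hp),\qquad -\hp<x_*<0<y_*<\hp,
\]
and $0<\theta<\hp$ along $X_*$ for $t\in(0,t_*)$.
\end{lem}

{\it Proof.} Put $a=x+\hp$, so that $Q=A\sin z-B\sin a$ and $H=C\sin y+B\cos a$. For $s\in[0,\hp)$, let $X_s$ be the solution with $(a,y,z)=(0,s,0)$ at $t=0$. Initially $P>0$ and $Q=0$. By \eqref{acc}, we have $\dot P\le0<\dot Q$ and $H>0$ when $a,y,z\in[0,\hp)$. So $Q>0$ for $t>0$ and all three coordinates increase, as long as they are less than $\hp$ and $P>0$. Notice also that $P>0$ forces $z<\hp$.

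\medskip

Case (a). During this motion,
\[
\dot z-\dot a=B\cos a+C(\sin y+\cos y)-A\cos z\ge A(\cos a-\cos z),
\]
with strict inequality when $a>0$. Hence $a<z\le\hp$ for $t>0$. The motion therefore continues until the first time at which $P=0$ or $y=\hp$. This time is finite because $Q$ increases. At this time $\dot P<0$ and $\dot y>0$. It follows that the set of $s$ for which only $P=0$ occurs, and the set of $s$ for which only $y=\hp$ occurs, are both relatively open in $[0,\hp)$.

The second set contains all $s$ near $\hp$, since $P=A$, $Q=0$ and $\dot Q=AC$ at $(a,y,z)=(0,\hp,0)$. The first set contains $s=0$. Indeed,
\[
\dot z-\dot y=C\sin y+B(\cos a+\sin a)-A\sin z\ge A(\sin y-\sin z),
\]
with strict inequality when $0<a<\hp$, so that $y<z\le\hp$ along $X_0$ for $t>0$. By connectedness, there is $s\in(0,\hp)$ for which $P=0$ and $y=\hp$ occur simultaneously. At that moment $z=\hp$ and $a<\hp$, and we take $X_*=X_s$.

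\medskip

Case (b). Rescale time so that $B=C=1$. By case (a), we may assume $2<A\le\frac52$. With $w=\hp-y$, the system reads
\[
\dot a=A\cos z-\sin w,\qquad \dot w=\sin a-A\sin z,\qquad \dot z=\cos a+\cos w .
\]
Take $w(0)\in(0,\frac43]$, and stop at the first time when $a=w$ or $z=\qp$. Until then $P\ge\sqrt2-1$ and $0\le a\le w\le\frac43$, so both $a-w$ and $z$ have positive derivatives. If $w(0)$ is small, we stop with $z<\qp$. We claim that if $w(0)=\frac43$, we stop with $a<w$.

First, $a\le\frac54z$. This is because at any time when $a=\frac54z$, including $t=0$,
\[
\dot a-\tfrac54\dot z\le\left(\tfrac52\cos z-\tfrac54\cos\tfrac{5z}4\right)-\left(\sin w+\tfrac54\cos w\right)<0 .
\]
Here the first bracket decreases in $z\in[0,\qp]$ from the value $\frac54$. The second exceeds $\frac54$, since $0<\tan\frac w2\le\tan\frac23<\frac45$.

Next let $\mu=\frac{w+a}2$, $\nu=\frac{w-a}2$, $\zeta=\qp-z$ and $\alpha=A/\sqrt2\in(1,1.77)$. Then
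\[
\dot\mu=\alpha\sin\zeta-\cos\mu\sin\nu,\qquad
\dot\nu=\sin\mu\cos\nu-\alpha\cos\zeta,\qquad
\dot\zeta=-2\cos\mu\cos\nu .
\]
The function $g=\sin\nu-\frac67\sin\zeta$ is positive at $t=0$, because $\sin\frac23>0.61>\frac67\sin\qp$. Suppose that it has a first zero no later than the stopping time. There $0\le\nu\le\zeta$, so $\mu=a+\nu\le\frac54z+\zeta\le\frac{5\pi}{16}$, and also $\dot\mu\ge0$. Since $\dot\mu=\frac12(P-Q)$ decreases in time, we get $\mu\ge\mu(0)=\frac23$ as well. The function $\sin\mu+\frac{12}7\cos\mu$ is concave on $[\frac23,\frac{5\pi}{16}]$ and exceeds $1.78$ at both endpoints. Using $\cos\nu\ge\cos\zeta$, we find at the first zero of $g$ that
\[
\dot g\ge\cos\nu\cos\zeta\left(\sin\mu+\tfrac{12}7\cos\mu-\alpha\right)>0,
\]
which is impossible. Thus $\nu>0$ at the stopping time, as claimed.

By connectedness, some $w(0)\in(0,\frac43)$ gives $a=w$ and $z=\qp$ simultaneously, say at time $t'$. The map $(a,w,z)\mapsto(w,a,\hp-z)$ fixes this point, takes solutions to time-reversed solutions, and exchanges $P$ and $Q$. So the orbit is symmetric about $t'$ and reaches $(a,w,z)=(w(0),0,\hp)$ at $t_*=2t'$, with $P,Q>0$ on $(0,t_*)$. \qed

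\nit{\bf Step 2:} Let $\Gamma_+$ be the projection of $X_*([0,t_*])$ to the $xy$-plane. Let $\Gamma_-=-\Gamma_+$, which is the projection of the orbit segment $RX_*([0,t_*])$. Denote by $\theta_\pm\in[0,\hp]$ the values of $\theta$ along these two orbits, viewed as functions on $\Gamma_\pm$. The arc $\Gamma_+$ lies in $\{x<0<y\}$ and cuts off the upper left corner of $K$. The arc $\Gamma_-$ lies in $\{y<0<x\}$ and cuts off the lower right corner. Let $\Omega$ be the closed part of $K$ between them, and define
\[
M=\left\{X\,\middle|\,(x,y)\in\Omega,\ -\hp\le\theta\le\pi\right\}.
\]
This compact set is invariant under $R$. Its image under $J$ is a set of the same kind for the system with $B$ and $C$ exchanged. Every statement below therefore has a counterpart under $J$, which needs no separate proof.

Over $K$ we have $\theta\le-\hp$ when $z=-\hp$, and $\theta\ge\pi$ when $z=\pi$. Together with $|\theta-z|<\hp$, this shows that on $M$
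\begin{equation}\label{signs}
-\hp\le z\le\pi,\qquad P\ge0\ \text{ if }z\le0,\qquad Q\ge0\ \text{ if }z\ge\hp .
\end{equation}
Moreover, when $\theta=\pm\hp$ we have $P=0$ and
\begin{equation}\label{vert}
\pm A\sin z=\sqrt{A^2-C^2\cos^2y}>\max\{B,\,C|\sin y|\}.
\end{equation}
Hence, by \eqref{acc},
\begin{equation}\label{wall}
\dot P\ \text{ has the sign of }\ x\theta\qquad\text{when }|x|=|\theta|=\hp .
\end{equation}

\begin{lem}\label{time}
There is $T>1$ such that no solution stays in $M$ for a time longer than $T$.
\end{lem}

{\it Proof.} Let $\chi(z)$ equal $0$ for $z\le0$, $\sin^2z$ for $z\in[0,\hp]$, and $1$ for $z\ge\hp$. Consider the $C^1$ function
\[
\Phi=(1-\chi(z))B\sin x+\chi(z)\,C\sin y .
\]
With $b=B\cos x\ge0$ and $c=C\cos y\ge0$, its derivative along the flow is
\[
\dot\Phi=\chi'H^2+(1-\chi)\,bP+\chi\,cQ .
\]
By \eqref{signs}, on $M$ we have $\dot\Phi=bP\ge0$ for $z\le0$, and $\dot\Phi=cQ\ge0$ for $z\ge\hp$. For $z\in[0,\hp]$,
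\[
\dot\Phi\ge A(b\cos^3z+c\sin^3z)-bc .
\]
If $bc=0$, this is nonnegative. If $bc>0$, it is positive, because H\"older's inequality
\[
1=\cos^2z+\sin^2z\le(b\cos^3z+c\sin^3z)^{2/3}(b^{-2}+c^{-2})^{1/3}
\]
gives $b\cos^3z+c\sin^3z\ge bc/\sqrt{b^2+c^2}>bc/A$. Thus $\dot\Phi\ge0$ on $M$, with equality only where $PQ\cos x\cos y=0$.

If the lemma fails, compactness yields a solution that stays in $M$ for all $t\ge0$. Its $\omega$-limit set contains a complete orbit in $M$ on which $\Phi$ is constant. By analyticity, one of $P$, $Q$, $\cos x$, $\cos y$ vanishes identically on this orbit, so $P\equiv0$ or $Q\equiv0$. The other component of the horizontal velocity is then bounded away from zero, and the orbit is unbounded. This is a contradiction. \qed

We will start orbits from the set
\[
I=M\cap\left(\{x=-\hp\}\cup\{y=-\hp\}\right).
\]
The main difficulty is that an orbit can touch the face $\{\theta=-\hp\}$ without leaving $M$, so the exit point need not depend continuously on the initial point. The next lemma shows that such an orbit cannot go on to reach the right or the upper side of $K$.

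\begin{lem}\label{fold}
Suppose that $X(0)\in I$ and $X([0,t''])\subset M$, and that $\theta=-\hp$ and $\dot P=0$ at some $t'\in[0,t'']$. Then $\theta<0$ and $x<\hp$ on $[t',t'']$.
\end{lem}

{\it Proof.} At time $t'$ we have $A\sin z\sin x=C\sin y\cos x$. By \eqref{vert}, this gives $z<0$, $|x|<\qp$ and $xy\le0$.

Assume first that $y(t')\le0\le x(t')$. For as long as $z<0$, we have $P\ge0>Q$, so $y\le0\le x$ and $H\le0$. Hence these inequalities and $z\le z(t')$ hold throughout $[t',t'']$. In particular $\theta<0$ there. Also $A|\sin z|>B$ by \eqref{vert}, and therefore
\[
|Q|=A|\sin z|+B\cos x\ge2B\cos x .
\]
Use $\eta=-y\in[0,\hp]$ as the independent variable. By \eqref{acc},
\[
\frac{dP}{d\eta}\le\frac{BC\sin\eta\cos x}{|Q|}\le\frac C2\sin\eta .
\]
Since $P(t')=0$, we obtain $P\le C\sin^2\frac\eta2$. Then $0\le A\cos z=P+C\cos\eta\le C\cos^2\frac\eta2$, which implies $|Q|\ge A|\sin z|\ge C\sin\frac\eta2$. So $dx/d\eta=P/|Q|\le\sin\frac\eta2$, and
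\[
x<\frac\pi4+\int_0^{\pi/2}\sin\frac\eta2\,d\eta=\frac\pi4+2-\sqrt2<\frac\pi2 .
\]
This argument did not use the assumption $X(0)\in I$.

If instead $x(t')\le0\le y(t')$, we apply it to the solution $RX(t'-t)$ for $t\in[0,t']$. We find $x(0)>-\hp$ and $y(0)\ge0$, which contradicts $X(0)\in I$. \qed

We now single out four closed subsets of $M$. The first two are the exits that we want:
\[
E_1=M\cap\{x=\hp,\ |\theta|\le\hp\},\qquad E_2=M\cap\{y=\hp,\ 0\le\theta\le\pi\}.
\]
The other two describe orbits that miss these exits on the left and on the right:
\begin{align*}
F_+&=M\cap\Big(\{x=-\hp,\ \theta\ge\hp\}\cup\{(x,y)\in\Gamma_+,\ \theta\ge\theta_+\}\cup\{\theta=\pi,\ \dot Q\le0\}\Big),\\
F_-&=M\cap\Big(\{y=-\hp,\ \theta\le0\}\cup\{(x,y)\in\Gamma_-,\ \theta\le\theta_-\}\cup\{\theta=-\hp,\ \dot P\le0\}\Big).
\end{align*}
The map $J$ exchanges the roles of $E_1$ and $E_2$, and of $F_+$ and $F_-$. Comparing the values of $x$, $y$ and $\theta$ on the various pieces, we see that
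\begin{equation}\label{disj}
F_+\cap F_-=F_+\cap E_1=F_-\cap E_2=\emptyset .
\end{equation}
For $p\in I$, let $X^p$ be the solution starting at $p$, and put
\[
\tau(p)=\sup\{t\ge0\mid X^p([0,t])\subset M\}\le T,\qquad e(p)=X^p(\tau(p)).
\]

\begin{lem}\label{exit}
Let $p\in I$, and let $Y$ be any of the sets $E_1,E_2,F_+,F_-$.

{\rm (i)} We have $e(p)\in E_1\cup E_2\cup F_+\cup F_-$.

{\rm (ii)} If $X^p(t)\in Y$ for some $t\in[0,\tau(p)]$, then $e(p)\in Y$. If $Y$ is $E_1$ or $E_2$, then also $t=\tau(p)$.

{\rm (iii)} The set $e^{-1}(Y)$ is closed, and $e$ is continuous on $e^{-1}(E_1)$ and on $e^{-1}(E_2)$.
\end{lem}

{\it Proof.} (i) One of the conditions defining $M$ fails at times arbitrarily soon after $\tau(p)$. Up to the symmetry $J$, there are four possibilities.

If $x\le\hp$ fails, then $x=\hp$ and $P\ge0$ at $e(p)$, so $e(p)\in E_1$. If $\theta\ge-\hp$ fails, then $\theta=-\hp$ and $\dot P\le0$, so $e(p)\in F_-$. If $x\ge-\hp$ fails, then $x=-\hp$ and $P\le0$. Here \eqref{wall} excludes $\theta=-\hp$, so $e(p)\in F_+$.

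Finally, suppose that the orbit enters the corner cut off by $\Gamma_+$. Then $\sin(\theta-\theta_+)\ge0$ at $e(p)$. So either $\theta\ge\theta_+$ and $e(p)\in F_+$, or else $\theta=-\hp$ and $\theta_+=\hp$. In the latter case $y=\hp$ and $Q<0$. Then $e(p)\notin I$ and the orbit was outside $M$ just before, which is impossible.

(ii) An orbit leaves $M$ immediately from any point of $E_1$, and from any point of the first piece of $F_+$. This is clear if $P\ne0$, and follows from \eqref{wall} if $P=0$.

From any other point of the second piece of $F_+$ with $\theta>\theta_+$, the orbit crosses $\Gamma_+$ transversally and leaves $M$. If $\theta=\theta_+$, then the point lies on $X_*$. In that case the orbit stays in $F_+$ until it reaches $X_*(t_*)\in F_+\cap E_2$, where it leaves $M$.

From a point of the third piece of $F_-$, the orbit leaves $M$ immediately if $\dot P<0$. If $\dot P=0$, then Lemma \ref{fold} shows that $\theta<0$ and $x<\hp$ at $e(p)$. So $e(p)\notin E_1\cup E_2\cup F_+$, and $e(p)\in F_-$ by (i). The remaining cases follow by applying $J$.

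(iii) Let $p_k\to p$ with $e(p_k)\in Y$, and let $t$ be any limit point of $\tau(p_k)$. Then $X^p([0,t])\subset M$ and $X^p(t)\in Y$. Both assertions now follow from (ii). \qed

\nit{\bf Step 3:} Call a continuous path in $I$, defined on a compact interval, a \emph{crossing} if $e$ takes one of its endpoints into $F_-$ and the other into $F_+$. For example,
\[
\gamma_0(s)=(-\hp,-\hp,s),\qquad s\in[0,\hp],
\]
is a crossing. Indeed, $\theta=s$ on it, so its endpoints lie in $F_-$ and $F_+$, and Lemma \ref{exit}(ii) applies.

\begin{lem}\label{shoot}
If $\gamma$ is a crossing and $j\in\{1,2\}$, then there is a compact subinterval of its domain on which $e\circ\gamma$ takes values in $E_j$ and $S_j\circ e\circ\gamma$ is a crossing.
\end{lem}

{\it Proof.} By the symmetry $J$, we may take $j=1$. Orient $\gamma$ so that $e\circ\gamma$ begins in $F_-$. By Lemma \ref{exit}(iii), we can define
\[
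s_0=\max\{s\mid e(\gamma(s))\in F_-\},\qquad
s_1=\min\{s\ge s_0\mid e(\gamma(s))\in F_+\cup E_2\}.
\]
Then $s_0<s_1$ by \eqref{disj}. Lemma \ref{exit}(i) gives $e\circ\gamma\in E_1$ on $(s_0,s_1)$. By Lemma \ref{exit}(iii), this also holds on $[s_0,s_1]$, and $e\circ\gamma$ is continuous there. The right side of $\Omega$ is $\{\hp\}\times[-y_*,\hp]$ and its left side is $\{-\hp\}\times[-\hp,y_*]$, so $S_1(E_1)\subset I$. It remains to examine the endpoints.

By \eqref{disj}, the point $e(\gamma(s_1))$ lies in $E_1\cap E_2$. It thus has $x=y=\hp$ and $\theta\in[0,\hp]$. Its image under $S_1$ has $x=y=-\hp$ and $\theta\le0$, and so belongs to $F_-$.

The point $e(\gamma(s_0))$ lies in $E_1\cap F_-$. So either it has $\theta=-\hp$, or it has $(x,y)=(\hp,-y_*)$ and $\theta\le0$. Its image under $S_1$ has $x=-\hp$ and $\theta=\hp$ in the first case, and $(x,y)=(-\hp,y_*)$ and $\theta\ge0=\theta_+$ in the second. In both cases it belongs to $F_+$. Lemma \ref{exit}(ii) completes the proof. \qed

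Now take a Manhattan walk. Let $j_k=1$ if its $k$-th step is horizontal, and $j_k=2$ if it is vertical. Starting from $\gamma_0$, Lemma \ref{shoot} produces crossings $\gamma_k=S_{j_k}\circ e\circ\gamma_{k-1}$ on a nested sequence of compact intervals. Let $z_0$ belong to all of them, and let $X$ be the solution starting at $\gamma_0(z_0)$. Define
\[
G_0={\rm id},\qquad G_k=G_{k-1}S_{j_k}^{-1},\qquad t_0=0,\qquad t_{k+1}=t_k+\tau(\gamma_k(z_0)).
\]
Since each $G_k$ takes solutions to solutions, induction gives
\[
X(t_k)=G_k\gamma_k(z_0)\qquad\text{and}\qquad X([t_k,t_{k+1}])\subset G_kM .
\]
Another induction shows that $G_k$ acts on the first two coordinates by
\[
(x,y)\mapsto\big(m_k\pi+(-1)^{n_k}x,\ n_k\pi+(-1)^{m_k}y\big).
\]
So $G_kM$ lies over $K_{m_k,n_k}$, as required. We have $t_{k+1}-t_k\le T$ by Lemma \ref{time}. The set $I$ is at a positive distance from $E_1\cup E_2$ and the velocity is bounded, so after increasing $T$ we also have $t_{k+1}-t_k\ge T^{-1}$.

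\medskip

\nit{\bf Step 4:} To bound the entropy, consider the walks made of the double steps
\[
(m,n)\to(m+1,n)\to(m+2,n)\qquad\text{and}\qquad(m,n)\to(m,n+1)\to(m,n+2),
\]
with $m$ and $n$ even. These are Manhattan walks. Fix $N$, choose one such walk for each of the $2^N$ possible sequences of the first $N$ double steps, and take the corresponding solutions from Step 3.

Suppose that two of these walks first part at $(m,n)$, the first going to the right and the second going up. At some time $t\le2NT$, the first solution lies over $K_{m+2,n}$. Every square visited by the second solution has first index at most $m$ or second index at least $n+2$. The distance between the two solutions at time $t$ is therefore at least $\pi$. Initially it is at most $\hp$, so it equals $2$ at some time in $[0,2NT]$. Since $2<\pi$, their distance on the torus equals $2$ at that time as well.

The flow on the torus thus has a $(2NT,1)$-separated set of $2^N$ points for every $N$. Its topological entropy is at least $\frac{\log2}{2T}$. \qed

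\begin{thebibliography}{99}
\small

\bibitem{Ar} V. I. Arnold, Sur la topologie des \'ecoulements stationnaires des fluides parfaits, C. R. Acad. Sci. Paris 261 (1965), 17--20.

\bibitem{DM} J. Denvir and R. S. MacKay, Consequences of contractible geodesics on surfaces, Trans. Amer. Math. Soc. 350 (1998), 4553--4568.

\bibitem{D} T. Dombre, U. Frisch, J. M. Greene, M. H\'enon, A. Mehr and A. M. Soward, Chaotic streamlines in the ABC flows, J. Fluid Mech. 167 (1986), 353--391.

\bibitem{EPR} A. Enciso, D. Peralta-Salas and \'A. Romaniega, Beltrami fields exhibit knots and chaos almost surely, Forum Math. Sigma 11 (2023), e56.

\bibitem{Gal} D. Galloway, ABC flows then and now, Geophys. Astrophys. Fluid Dyn. 106 (2012), 450--467.

\bibitem{Ga} J.-L. Gautero, Chaos lagrangien pour une classe d'\'ecoulements de Beltrami, C. R. Acad. Sci. Paris S\'er. II 301 (1985), 1095--1098.

\bibitem{HT} S. P. Hastings and W. C. Troy, A shooting approach to the Lorenz equations, Bull. Amer. Math. Soc. 27 (1992), 298--303.

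\bibitem{He} M. H\'enon, Sur la topologie des lignes de courant dans un cas particulier, C. R. Acad. Sci. Paris 262 (1966), 312--314.

\bibitem{Ka} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, Publ. Math. IH\'ES 51 (1980), 137--173.

\bibitem{KY} J. Kennedy and J. A. Yorke, Topological horseshoes, Trans. Amer. Math. Soc. 353 (2001), 2513--2530.

\bibitem{KlY} I. Klapper and L.-S. Young, Rigorous bounds on the fast dynamo growth rate involving topological entropy, Comm. Math. Phys. 173 (1995), 623--646.

\bibitem{LiY} Z. Lian and L.-S. Young, Lyapunov exponents, periodic orbits, and horseshoes for semiflows on Hilbert spaces, J. Amer. Math. Soc. 25 (2012), 637--665.

\bibitem{LS} Y. Lima and O. Sarig, Symbolic dynamics for three-dimensional flows with positive topological entropy, J. Eur. Math. Soc. 21 (2019), 199--256.

\bibitem{MP} A. J. Maciejewski and M. Przybylska, Non-integrability of ABC flow, Phys. Lett. A 303 (2002), 265--272.

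\bibitem{Mo} J. Moser, Stable and Random Motions in Dynamical Systems, Princeton University Press, 1973.

\bibitem{PZ} D. Papini and F. Zanolin, On the periodic boundary value problem and chaotic-like dynamics for nonlinear Hill's equations, Adv. Nonlinear Stud. 4 (2004), 71--91.

\bibitem{SL} W. Szumi\'nski and J. Llibre, Dynamics, periodic orbits and $C^1$ non-integrability of the ABC flow, arXiv:2609.17449 (2026).

\bibitem{XYZ} J. Xin, Y. Yu and A. Zlato\v s, Periodic orbits of the ABC flow with $A=B=C=1$, SIAM J. Math. Anal. 48 (2016), 4087--4093.

\bibitem{ZKLH} X.-H. Zhao, K.-H. Kwek, J.-B. Li and K.-L. Huang, Chaotic and resonant streamlines in the ABC flow, SIAM J. Appl. Math. 53 (1993), 71--77.

\bibitem{Z1} S. L. Ziglin, On the absence of a real-analytic first integral for ABC flow when $A=B$, Chaos 8 (1998), 272--273.

\bibitem{Z2} S. L. Ziglin, An analytic proof of the nonintegrability of the ABC-flow for $A=B=C$, Funct. Anal. Appl. 37 (2003), 225--227.

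\end{thebibliography}
\end{document}
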